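# Fixed speed competition on long-range and scale-free percolation: equal speeds and Gumbel fluctuations of distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider colors that spread at the same fixed speed on long-range percolation in dimension $d$, where vertices at distance $r$ are joined with probability of order $r^{-s}$, with $d<s<2d$. Vertex weights with a finite second moment are allowed, so the degrees may follow a power law. Graph distances in this model are of order $(\log r)^\Delta$, where $\Delta=1/\log_2(2d/s)$. We prove that they fluctuate on the scale $(\log r)^{\Delta-1}$ and have a Gumbel limit. Distances between different pairs of vertices are asymptotically independent, even when the pairs share an endpoint.

As a consequence, the colors coexist with high probability, and the density of each color is an explicit function of the Euclidean distances to the sources. Two colors released together on a torus paint one half each. The main step is a strong law for the size of a ball: unlike in the configuration model, it carries no random growth factor.

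## 1. Introduction and results

### 1.1. The model and the main result

Fix $d\ge1$, $s\in(d,2d)$ and $\beta>0$. The vertex set $\Lambda$ is either $\mathbb Z^d$ or the torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$, and $|x-y|$ is the Euclidean distance in $\Lambda$. The vertices carry i.i.d. weights $W_x$ with
$$W\ge w_0>0,\qquad \mathbb E[W]=1,\qquad \mathbb E[W^2]<\infty. \tag{1.1}$$
Nearest neighbors are always joined. Given the weights, every other pair $\{x,y\}$ is joined independently with probability
$$1-\exp\{-\beta W_xW_y|x-y|^{-s}\}.$$
For $W\equiv1$ this is *long-range percolation*. In general it is the *scale-free percolation* of [10]. If $\mathbb P(W>w)$ is regularly varying with index $-\alpha<-2$, the degrees have power-law exponent $\tau=1+\alpha s/d$. We write $D(x,y)$ for the graph distance, and set
$$\theta:=d/s\in(\tfrac12,1),\qquad \eta:=\log_2(2\theta)\in(0,1),\qquad \Delta:=1/\eta .$$

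On this graph we run the competition that van der Hofstad and Komjáthy [14] studied on the configuration model. Color $i\in\{1,\dots,k\}$ is released at a source $x_i$ at time $h_i(n)$, unless $x_i$ is already painted. A painted vertex never changes color, and passes its color to its unpainted neighbors one time unit later. Simultaneous arrivals may be settled by any rule.

In [14], both the outcome of the competition and the fluctuations of distances are governed by random variables that measure the early growth around the sources. We show that geometry removes these variables altogether:

1.) The fluctuations of a distance come from a single long edge in the bulk of the shortest path. They do not depend on the neighborhoods of its endpoints.

2.) Every color has a positive density almost everywhere, and this density is deterministic once the positions of the sources are given.

To state the results we need the following quantities.

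**Definition 1.1 (Mean growth, centering and scale).** On $\mathbb Z^d$, for integers $t\ge0$, let
$$V(t):=\sum_{y:\,D(0,y)<t}W_y,\qquad v(t):=\mathbb E[W_0V(t)].$$
Let $\kappa$ be $\Gamma(1-\theta)$ times the volume of the Euclidean unit ball, and define
$$a(r):=\min\{t: v(t)\ge\kappa r^d\},\qquad b(r):=a(\mathrm e^{1/s}r)-a(r).$$

For long-range percolation, $V(t)$ is the number of vertices in a ball and $v(t)$ is its mean.

**Theorem 1.2 (Proportion of vertices painted by each color).** *Let $\Lambda=\mathbb T_n$. Assume that $x_i/n\to\xi_i$, for distinct points $\xi_1,\dots,\xi_k$ of $(\mathbb R/\mathbb Z)^d$, and that $h_i(n)/b(n)\to h_i\in\mathbb R$. Let $\mathcal C_i$ be the set eventually painted by color $i$. Then, for every continuous function $\varphi$ on $(\mathbb R/\mathbb Z)^d$,*
$$\frac1{n^d}\sum_{x\in\mathcal C_i}\varphi(x/n)\xrightarrow{\ \mathbb P\ }\int\varphi(\zeta)f_i(\zeta)\,\mathrm d\zeta,\qquad f_i(\zeta):=\frac{\mathrm e^{-h_i}|\zeta-\xi_i|^{-s}}{\sum_{j=1}^k\mathrm e^{-h_j}|\zeta-\xi_j|^{-s}} .$$

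**Corollary 1.3 (Even split).** *If two colors are released at the same time from two independent uniform vertices of $\mathbb T_n$, then the proportion painted by each tends to $1/2$ in probability.*

**Remark 1.4.** The density $f_i$ has the form of Huff's gravity rule for the market share of a shop [15]. A head start of $h$ steps amounts to starting from a whole ball of radius $h$. It is worth nothing when $h=o(b(n))$, although such a ball can be larger than every power of $\log n$.

Theorem 1.2 follows from our main result, which describes the distances.

**Theorem 1.5 (Fluctuations of typical distances).** *We have $a(r)\asymp(\log r)^\Delta$ and $b(r)\asymp(\log r)^{\Delta-1}$. On $\mathbb Z^d$, for every $y\in\mathbb R$,*
$$\lim_{|x|\to\infty}\mathbb P\Big(\frac{D(0,x)-a(|x|)}{b(|x|)}\ge y\Big)=\exp\{-\mathrm e^{y}\}. \tag{1.2}$$
*More generally, let $x_1,\dots,x_k$ be vertices of $\mathbb Z^d$ or of $\mathbb T_n$, depending on $n$, with $|x_i-x_j|/n\to\delta_{ij}\in(0,\infty)$ for $i<j$. Then*
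$$\Big(\frac{D(x_i,x_j)-a(n)}{b(n)}\Big)_{i<j}\xrightarrow{\ d\ }\big(s\log\delta_{ij}+\log E_{ij}\big)_{i<j}, \tag{1.3}$$
*where the $E_{ij}$ are independent exponential variables with mean one.*

### 1.2. A strong law for the growth of balls

The proofs rest on the following result, which is of independent interest. Write $\nabla f(p):=f(p)-f(p-1)$ and
$$z(t):=\sum_{p,q\ge1,\ p+q\le t}\nabla v(p)\nabla v(q).$$

**Theorem 1.6 (Growth of balls).** *On $\mathbb Z^d$, $V(t)/v(t)\to1$ almost surely and in $L^1$, and*
$$v(t)\sim\kappa\,(\beta z(t))^\theta . \tag{1.4}$$
*Further, there is a positive, increasing, concave and continuously differentiable function $L$ on $(0,\infty)$, with $L(2t)=2\theta L(t)$, such that $\log v(t)=L(t)+O(\log t)$.*

**Remark 1.7.** The function $L$ is not explicit. In terms of it,
$$a(r)=L^{-1}(d\log r)+O\big((\log r)^{\Delta-1}\log\log r\big),\qquad b(r)\sim\theta/L'(a(r)).$$
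The function $\phi(r):=L^{-1}(d\log r)/(\log r)^\Delta$ satisfies $\phi(r^{2\theta})=\phi(r)$. Thus $\log\log$-periodicity can occur in the centering and in the scale, but not in the limit law.

### 1.3. Discussion and open problems

We first review competition on graphs without geometry. For exponential passage times with equal rates, the colors take random positive shares on random regular graphs [2], and on the configuration model with finite variance degrees [1]. For $\tau\in(2,3)$, a single color takes almost everything [9]. For fixed equal speeds and $\tau\in(2,3)$, it is shown in [14], under an absolute continuity assumption, that coexistence occurs when the two growth variables are within a factor $\tau-2$ of each other, and fails otherwise. In all these cases the early growth is decisive.

The same is true for distances. The limit law in [5] for finite variance degrees contains a Gumbel variable, but also one branching process limit for each endpoint. Spatial first-passage models in their mean-field regime are treated in [17] for competition and in [11] for fluctuations.

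For $d<s<2d$ the graph is far from a tree and the branching process approximation fails. The study of its distances goes back to Benjamini and Berger [4]. Biskup [6] proved that $D(0,x)=(\log|x|)^{\Delta+o(1)}$ for long-range percolation. Biskup and Lin [8] obtained the order up to constants, and the leading term in a continuum model. Biskup and Krieger [7] obtained the leading term $\phi(r)(\log r)^\Delta$ on $\mathbb Z^d$ for all but countably many $\beta$, and showed that $\phi$ is not constant for large $\beta$. For scale-free percolation, bounds on the exponent are given in [13, 16].

To our knowledge, neither the order nor the law of the fluctuations was known, even for $W\equiv1$ and $d=1$. Theorem 1.5 also gives the leading term for every $\beta$, and in the presence of weights.

Several ingredients below are borrowed. Cutting a path at a long edge and applying the BK inequality is due to Trapman [20], and is also used in [8]. Joining two balls by one edge is the basis of the hierarchy in [6]. An equation like (1.4) was derived heuristically by Hallatschek and Fisher [12], and Paulose and Hallatschek [18] predicted that long jumps preserve diversity. The contraction in Section 4 is the classical one for monotone maps that are homogeneous of degree less than one [19].

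#### Open problems

A. For power-law weights, (1.1) covers $\tau>1+2s/d$. We expect the same behavior for all $\tau>3$, with a truncated mean in place of $v$. Our proof does not reach that range.

B. Is $L$ strictly concave, and does the $O(\log t)$ term in Theorem 1.6 have a universal coefficient?

C. It would be interesting to allow random passage times, or to drop the nearest-neighbor edges and work on the infinite cluster.

### 1.4. Overview of the proof and structure of the paper

Section 2 contains two tools, one for cutting a path at an edge and one for joining two balls by an edge. The proof then has four phases.

(i) *Doubling phase* (Section 3). Doubling the radius multiplies the logarithm of the size of a ball by about $2\theta$. We construct $L$ from the concave majorant of $\log v$, and show that $\log V(t)\ge(1-o(1))L(t)$ almost surely.

(ii) *Forgetting the source* (Section 4). This precision suffices to show that almost all of a ball is reached through a single edge between two much smaller balls. Hence $V(t)$ is close to a monotone function of the earlier sizes that is homogeneous of degree $\theta$. An advantage by a factor $\lambda$ shrinks to $\lambda^\theta$ at the next scale, and eventually disappears.

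(iii) *Fine structure of the growth* (Section 5). From (1.4) we deduce that $L$ has no corners, and that $\log v$ is asymptotically linear on windows of length $t^{1-\eta}$.

(iv) *Connecting the balls* (Section 6). The edges between balls around different pairs of vertices are conditionally independent, and their intensities are now deterministic. This gives Theorems 1.5 and 1.2.

#### Notation

The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on the model and on parameters fixed in the proof at hand. We write $f\asymp g$ if $cg\le f\le Cg$, and $f\sim g$ if $f/g\to1$. We put $u:=\log v$.

Let $\widehat{\mathbb P}(A):=\mathbb E[W_0\mathbf 1_A]$. This probability measure is equivalent to $\mathbb P$, satisfies $\widehat{\mathbb P}\ge w_0\mathbb P$, and gives $v(t)=\widehat{\mathbb E}[V(t)]$. A tilde denotes an independent copy under $\widehat{\mathbb P}$, and $\widetilde{\mathbb E}$ is the expectation over that copy.

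Paths are self-avoiding, and the *size* of a path is its number of vertices. So $D(x,y)<t$ means that a path of size at most $t$ joins $x$ and $y$. We work on $\mathbb Z^d$ unless the torus is mentioned.

## 2. Cutting and joining paths

In this section $\Lambda$ is $\mathbb Z^d$ or $\mathbb T_n$. We build the graph from the weights and from independent uniform labels, one for each pair of vertices.

Given $R\ge1$, let $Q_x:=\{y:|y-x|\le R\}$. Let $V_x^R(t)$ be the total weight of the vertices reached from $x$ by a path of size at most $t$ inside $Q_x$, and put $V^R:=V_0^R$. Define
$$v_\Lambda(t):=\sum_y\mathbb E[W_0W_y;\,D(0,y)<t],\qquad \sigma_\Lambda(t):=\sum_{i=1}^{t-1}v_\Lambda(i)v_\Lambda(t-i),$$
$$e_R(t):=\sum_y\mathbb E[W_0W_y;\ \text{some path of size at most $t$ from $0$ to $y$ leaves }Q_0].$$
On $\mathbb Z^d$ we drop the subscript $\Lambda$. Clearly
$$0\le v_\Lambda(t)-\widehat{\mathbb E}[V^R(t)]\le e_R(t). \tag{2.1}$$

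We use the van den Berg–Kesten–Reimer inequality [3]: for countably many independent real random variables, the probability that two events are certified by disjoint sets of these variables is at most the product of their probabilities.

**Lemma 2.1 (Cutting at an edge).** *Let $|y-y'|>1$. Let $\mathcal A$ be a set of possible paths from $x$ to $y$, and $\mathcal B$ a set of possible paths from $y'$ to $x'$. Let $A$ and $B$ be the events that some member of $\mathcal A$, respectively $\mathcal B$, is present. Let $F$ be the event that the graph contains a path formed by a member of $\mathcal A$, the edge $yy'$ and a member of $\mathcal B$. Then*
$$\mathbb E[W_xW_{x'};F]\le\beta|y-y'|^{-s}\,\mathbb E[W_xW_y;A]\,\mathbb E[W_{y'}W_{x'};B].$$

*Proof.* Let $F'$ be the event that vertex-disjoint members of $\mathcal A$ and $\mathcal B$ are present. It does not involve the label of $\{y,y'\}$. Integrating out this label bounds the left-hand side by $\beta|y-y'|^{-s}\mathbb E[W_xW_yW_{y'}W_{x'};F']$. On $F'\cap\{W_xW_y>w\}\cap\{W_{y'}W_{x'}>w'\}$, the events $A\cap\{W_xW_y>w\}$ and $B\cap\{W_{y'}W_{x'}>w'\}$ are certified by disjoint sets of weights and labels. Apply the inequality above and integrate over $w,w'>0$. ∎

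A path of size at most $t$ from $0$ that leaves $Q_0$ has an edge longer than $R/t$. One that ends at $x$ has an edge of length at least $|x|/t$. Summing Lemma 2.1 over this edge and over its position in the path gives
$$e_R(t)\le C(R/t)^{d-s}\sigma_\Lambda(t)\qquad(R\ge t), \tag{2.2}$$
$$\mathbb E[W_0W_x;\,D(0,x)<t]\le\beta(t/|x|)^s\sigma_\Lambda(t)\qquad(|x|>t). \tag{2.3}$$

Next we join two balls. Fix $R$ and integers $(i,j,t)$, and let $|x-x'|\ge10R$. Let $M(x,x')$ be the event that, for some $p\le i$ and $q\le j$ with $p+q\le t$, an edge joins a vertex counted in $V^R_x(p)$ to a vertex counted in $V^R_{x'}(q)$. This event implies $D(x,x')<t$. Put
$$Z(f,g):=\sum_{1\le p\le i,\ 1\le q\le j,\ p+q\le t}\nabla f(p)\nabla g(q).$$
Given the weights and all edges of length at most $2R$, the probability that $M(x,x')$ fails is
$$\exp\big\{-\big(1+O(R/|x-x'|)\big)\,\beta|x-x'|^{-s}Z(V_x^R,V_{x'}^R)\big\}. \tag{2.4}$$
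The implied constant is deterministic, and the factor $1+O(\cdot)$ is at least $2^{-s}$.

**Lemma 2.2 (Joining by one edge).** *On $\mathbb Z^d$, let $10R\le\rho<\rho'$ and $X:=\sum_{\rho<|x|\le\rho'}W_x\mathbf 1_{M(0,x)}$. Let $\mathcal F$ be generated by the weights and labels inside $Q_0$. Then, under $\widehat{\mathbb P}$,*
$$\widehat{\mathbb E}[X\mid\mathcal F]=\sum_{\rho<|x|\le\rho'}\widetilde{\mathbb E}\Big[1-\mathrm e^{-(1+O(R/\rho))\beta|x|^{-s}Z(V^R,\widetilde V^R)}\Big],\qquad \operatorname{Var}(X\mid\mathcal F)\le C(R\rho')^d .$$

*Proof.* Given $\mathcal F$, the term of $x$ depends only on the weights and labels inside $Q_x$, and on the labels between $Q_0$ and $Q_x$. These are independent of $\mathcal F$. The factor $W_x$ turns the law of $V_x^R$ into that of $\widetilde V^R$, so (2.4) gives the mean. Terms with $|x-x'|>2R$ are conditionally independent, and each term has second moment at most $\mathbb E[W^2]$. This gives the variance. ∎

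## 3. The doubling phase

We have $\widehat{\mathbb E}[V^R(t)]\le CR^d$ and $v(1)=\mathbb E[W^2]\ge1$. For $t\ge2$, take $R=t\sigma(t)^{1/s}$ in (2.1) and (2.2). This yields $v(t)\le Ct^d\sigma(t)^\theta$, and hence
$$u(t)\le\theta\max_{1\le i<t}\big(u(i)+u(t-i)\big)+C\log(t+2). \tag{3.1}$$
By induction, $u(t)\le Ct$ for $t\ge1$. So there is a smallest nonnegative concave function $\bar u$ on $[0,\infty)$ with $\bar u\ge u$ at the positive integers. It is nondecreasing. By (3.1), the concave function $2\theta\bar u(t/2)+C\log(t+2)$ is also such a majorant, so
$$\bar u(t)\le2\theta\,\bar u(t/2)+C\log(t+2)\qquad(t\ge0). \tag{3.2}$$

**Lemma 3.1 (The growth profile).** *The limit $L(t):=\lim_k(2\theta)^{-k}\bar u(2^kt)$ exists. It is concave and satisfies $L(2t)=2\theta L(t)$ and $L(t)\asymp t^\eta$. Moreover,*
$$L(t)-C\log(t+2)\le\bar u(t)\le L(t)+o(t^\eta). \tag{3.3}$$

*Proof.* By (3.2), the nonnegative sequence $(2\theta)^{-k}\bar u(2^kt)$ increases by at most $C(2\theta)^{-k}\log(2^kt+2)$ at step $k$. These bounds sum to at most $C\log(t+2)$. This proves convergence and the first inequality in (3.3). Concavity and the scaling relation pass to the limit. The convergence is uniform on $[1,2]$, because the functions are monotone and the limit is continuous there. This gives the second inequality.

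It remains to show that $L$ is not identically zero. Consider the events
$$A_k:=\{V^{R_k}(2^kt_0)\ge c_0R_k^d\},\qquad\text{where } R_{k+1}:=3\rho_k,\quad\rho_k^s:=c_0^2R_k^{2d},$$
and $t_0:=\lceil dR_0\rceil+1$. For small $c_0$, the nearest-neighbor edges make $A_0$ certain for every $R_0\ge1$.

Apply Lemma 2.2 with $R=R_k$, $\rho=\rho_k$, $\rho'=2\rho_k$, $i=j=2^kt_0$ and $t=i+j$. Then $Z(f,g)=f(i)g(j)$ and $X\le V^{R_{k+1}}(2^{k+1}t_0)$. If $\widehat{\mathbb P}(A_k)\ge1/2$ and $\rho_k\ge10R_k$, then $\widehat{\mathbb E}[X\mid\mathcal F]\ge c_1\rho_k^d$ on $A_k$, where $c_1$ depends only on $d,s,\beta$. Fix $c_0\le3^{-d}c_1/2$. Chebyshev's inequality gives
$$\widehat{\mathbb P}(A_k\setminus A_{k+1})\le C(R_k/R_{k+1})^d.$$
Now $R_{k+1}$ is a constant times $R_k^{2\theta}$, and $2\theta>1$. So for large $R_0$ we have $\rho_k\ge10R_k$ and $\log R_k\ge(2\theta)^k$ for all $k$, and the errors sum to less than $1/2$. By induction $\widehat{\mathbb P}(A_k)\ge1/2$ for all $k$, and therefore $L(t_0)>0$. ∎

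Concavity and scaling imply, for the one-sided derivatives $L'_\pm$,
$$\theta\big(L(i)+L(j)\big)\le L(i+j),\qquad (2\theta-1)L(t)/t\le L'_\pm(t)\le L(t)/t . \tag{3.4}$$
By (3.3), $u(i)\le L(i)+o(t^\eta)$ uniformly in $1\le i\le t$. Consequently
$$z(t)\le\sigma(t)\le\exp\{L(t)/\theta+o(t^\eta)\}. \tag{3.5}$$

So far $u$ could lie far below $\bar u$ at many times. The next lemma finds enough times at which they agree.

**Lemma 3.2 (Splitting a time).** *Every large integer $t$ is a sum $i+j$ of integers in $[t/5,4t/5]$ with $u(j)=\bar u(j)$ and $\bar u(i)+\bar u(j)=2\bar u(t/2)$.*

*Proof.* By minimality, $\bar u$ is affine between consecutive integers, and it equals $u$ wherever its slope changes. Let $[t_-,t_+]$ be a maximal interval containing $t/2$ on which $\bar u$ is affine. By (3.3),
$$\frac{\bar u(4x)-\bar u(2x)}{\bar u(2x)-\bar u(x)}\to2\theta\ne2,$$
so $\bar u$ is not affine on $[x,4x]$ for large $x$. Hence $t_+\le4t_-$ for large $t$. Let $j$ be an endpoint nearest to $t/2$. Then $i:=t-j$ also lies in $[t_-,t_+]$, and the claims follow. ∎

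**Proposition 3.3.** *Almost surely, $\log V(t)\ge(1-o(1))L(t)$. In particular, $u(t)\sim L(t)$.*

*Proof.* Let $\delta>0$ be so small that $(1+\delta)L(4t/5)\le(1-4\delta)L(t)$ for all $t$, which is possible by (3.4). For an integer $T\ge0$, define
$$r(t)^d:=\mathrm e^{(1+\delta)L(t)},\qquad H_t:=\{V^{r(t)}(t+T)\ge\mathrm e^{(1-\delta)L(t)}\}.$$
Split a large $t$ as $i+j$ by Lemma 3.2, and put $R:=r(4t/5)$.

*Step 1.* We show that
$$\widehat{\mathbb E}\big[1\wedge \mathrm e^{-L(j)}V^R(j)\big]\ge\mathrm e^{-o(t^\eta)}. \tag{3.6}$$
Fix $\delta'\in(0,\delta)$ and let $S^d:=\mathrm e^{(1+\delta')L(j)}$, so that $S\le R$. By (2.2) and (3.5),
$$e_S(j)\le\exp\{(1-\delta'(1/\theta-1)+o(1))L(j)\}.$$
This is $o(v(j))$, because $u(j)=\bar u(j)\sim L(j)$. Thus $Y:=V^S(j)-W_0$ has mean $(1+o(1))v(j)$ under $\widehat{\mathbb P}$. Since $0\le Y\le\sum_{0<|y|\le S}W_y$, its second moment is at most $CS^{2d}$. The Paley–Zygmund inequality gives
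$$\widehat{\mathbb P}(Y\ge v(j)/3)\ge\mathrm e^{-(2\delta'+o(1))L(j)}.$$
As $\delta'$ is arbitrary, (3.6) follows.

*Step 2.* Apply Lemma 2.2 to the triple $(i+T,j,t+T)$, with $\rho^s:=\mathrm e^{(1-\delta)L(i)+L(j)}$ and $\rho':=2\rho$. By Lemma 3.2 and (3.3), $\theta(L(i)+L(j))\sim L(t)$. Hence
$$R^d\le\mathrm e^{(1-4\delta)L(t)},\qquad \mathrm e^{(1-\theta\delta-o(1))L(t)}\le\rho^d\le\mathrm e^{L(t)}.$$
For large $t$ we get $\rho\ge10R$ and $2\rho+R\le r(t)$, so $X\le V^{r(t)}(t+T)$. On the event $H_i\in\mathcal F$, (3.6) gives
$$\widehat{\mathbb E}[X\mid\mathcal F]\ge\rho^d\mathrm e^{-o(t^\eta)}\ge2\mathrm e^{(1-\delta)L(t)}.$$
By Chebyshev's inequality, for large $t$ and uniformly in $T$,
$$\widehat{\mathbb P}(H_i\setminus H_t)\le(R/\rho)^d\mathrm e^{o(t^\eta)}\le\mathrm e^{-\delta L(t)}. \tag{3.7}$$

*Step 3.* Starting from $t_0=t$, let $t_{l+1}$ be the summand $i$ in the splitting of $t_l$. Stop at the first index $K$ with $r(t_K)\le\sqrt t$. Then $K\le C\log t$ and $L(t_K)\ge c\log t$. Choose $T:=\lceil d\sqrt t\rceil$. For large $t$, the nearest-neighbor edges make $H_{t_K}$ certain. Summing (3.7),
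$$\widehat{\mathbb P}\big(V(t+\lceil d\sqrt t\rceil)<\mathrm e^{(1-\delta)L(t)}\big)\le Ct^{-c}.$$
Apply the Borel–Cantelli lemma along $t=\lceil(1+\delta)^l\rceil$. Since $V$ is monotone and $L$ is concave, $\liminf\log V(t)/L(t)\ge(1-\delta)/(1+\delta)$ almost surely. Now let $\delta\downarrow0$. The statement about $u$ follows from this and (3.3). ∎

## 4. Forgetting the source

By the scaling of $L$, we can fix $\varepsilon\in(0,1/10)$ such that
$$L(2\varepsilon t)\le\tfrac12(1/\theta-1)L(t)\qquad\text{for all }t. \tag{4.1}$$
For large integers $t$, set
$$m:=\lceil(1-\varepsilon)t\rceil,\qquad R^d:=\exp\{L((1-\varepsilon/2)t)\}.$$
By (3.4) there is a $c_1>0$ with
$$L(m)+c_1t^\eta\le\log R^d\le L(t)-c_1t^\eta. \tag{4.2}$$

Write $M_t$ and $Z_t$ for the objects of Section 2 with this $R$ and the triple $(m,m,t)$. The form $Z_t$ is symmetric. For sequences vanishing at $0$,
$$Z_t(f,g)=\sum_{q=1}^m\nabla g(q)\,f\big(m\wedge(t-q)\big). \tag{4.3}$$
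Only values of $f$ on $[\varepsilon t/2,t)$ appear here.

**Lemma 4.1 (One long edge is enough).** *Let $t\to\infty$. Let $\Lambda=\mathbb Z^d$, or let $\Lambda=\mathbb T_n$ with $d\log n=L(t)+o(t^\eta)$. There is a $c_2>0$ such that, for large $t$ and $|x-x'|\ge10R$,*
$$\mathbb E[W_xW_{x'};\,D(x,x')<t,\ M_t(x,x')\text{ fails}]\le|x-x'|^{-s}\,\mathrm e^{L(t)/\theta-c_2t^\eta}. \tag{4.4}$$
*On $\mathbb Z^d$, the two nonnegative quantities*
$$z(t)-Z_t(v,v)\qquad\text{and}\qquad\widehat{\mathbb E}\,\widetilde{\mathbb E}\big[Z_t(V,\widetilde V)-Z_t(V^R,\widetilde V^R)\big] \tag{4.5}$$
*are at most $\mathrm e^{L(t)/\theta-c_2t^\eta}$.*

*Proof.* Choose $\gamma_t=o(t^\eta)$ with $v(i)+\mathrm e^{L(i)}\le\mathrm e^{L(i)+\gamma_t}$ for all $i\le t$. We claim that
$$e_R(i)\le\mathrm e^{L(i)-ct^\eta},\qquad v_\Lambda(i)\le\mathrm e^{L(i)+\gamma_t}\qquad(i\le m). \tag{4.6}$$
Suppose the second bound holds below $i$. Then (2.2) and (3.4) give
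$$e_R(i)\le\exp\{L(i)-(1/\theta-1)(\log R^d-L(i))+2\gamma_t+C\log t\}.$$
By (4.2), this proves the first bound at $i$. On the torus, (4.2) gives $R=o(n)$, so the graph inside $Q_0$ has the same law as on $\mathbb Z^d$. Hence (2.1) gives $v_\Lambda(i)\le v(i)+e_R(i)$ in both cases, and the induction is complete.

For $m<i\le t$ we have $v_\Lambda(i)\le\mathrm e^{L(t)+o(t^\eta)}$. On the torus this follows from $v_\Lambda(i)\le\mathbb E[W^2]+n^d$. Combining this with (4.1), (4.6) and (3.4), we obtain
$$B:=\sum_{m<p<t}v_\Lambda(p)v_\Lambda(t-p)+\sum_{p,q\le m,\ p+q\le t}e_R(p)v_\Lambda(q)\le\mathrm e^{L(t)/\theta-ct^\eta}.$$

Now cut a shortest path from $x$ to $x'$ at a longest edge, into pieces of sizes $p$ and $q$ with $p+q\le t$. That edge has length at least $|x-x'|/t$. If $M_t(x,x')$ fails, then either $p\vee q>m$, or $p,q\le m$ and one of the pieces leaves $Q_x$ or $Q_{x'}$, respectively. By Lemma 2.1, the left-hand side of (4.4) is at most $2\beta(t/|x-x'|)^sB$.

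The first quantity in (4.5) is at most $2B$ by definition. So is the second: replace one argument at a time, and use (4.3) and (2.1). ∎

For a nondecreasing sequence $f$ with $f(0)=0$, define
$$\Phi_t(f):=\kappa\beta^\theta\,\widetilde{\mathbb E}\big[Z_t(f,\widetilde V)^\theta\big].$$

**Proposition 4.2 (Recursion for the size of a ball).** *For large $t$,*
$$\widehat{\mathbb E}\,|V(t)-\Phi_t(V)|\le\mathrm e^{L(t)-ct^\eta}.$$

*Proof.* Call a quantity *negligible* if the mean of its absolute value satisfies a bound of this form. Fix $\gamma\in(0,(c_1\wedge c_2)/2)$. Let $X$ be as in Lemma 2.2, with
$$\rho^d:=\mathrm e^{L(t)-\gamma t^\eta},\qquad(\rho')^d:=\mathrm e^{L(t)+\gamma t^\eta}.$$
Then $X\le V(t)$. Split the difference according to whether $|x|\le\rho$, $\rho<|x|\le\rho'$ or $|x|>\rho'$. By (4.4), (2.3) and (3.5),
$$\widehat{\mathbb E}[V(t)-X]\le C\rho^d+C\rho^{d-s}\mathrm e^{L(t)/\theta-c_2t^\eta}+(\rho')^{d-s}\mathrm e^{L(t)/\theta+o(t^\eta)}.$$
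Since $0<1/\theta-1<1$, the difference $V(t)-X$ is negligible. So is $X-\widehat{\mathbb E}[X\mid\mathcal F]$, by (4.2), since its $L^2$ norm is at most $C(R\rho')^{d/2}$.

For $A\ge0$ we have $\int_{\mathbb R^d}(1-\mathrm e^{-A|x|^{-s}})\,\mathrm dx=\kappa A^\theta$. For $|x|>\rho$, moving $x$ within a unit cube changes $|x|^{-s}$ by a factor $1+O(1/\rho)$. Therefore, uniformly in $A$,
$$\sum_{\rho<|x|\le\rho'}\big(1-\mathrm e^{-(1+O(R/\rho))A|x|^{-s}}\big)=\kappa A^\theta+O\big(A^\theta R/\rho+\rho^d+A(\rho')^{d-s}\big).$$
Take $A=\beta Z_t(V^R,\widetilde V^R)$, whose mean is at most $\beta z(t)$. By (3.5) and Jensen's inequality, the error terms are negligible.

Finally, replace $(V^R,\widetilde V^R)$ by $(V,\widetilde V)$ in $A^\theta$. The change is negligible by the bound on (4.5), the inequality $|x^\theta-y^\theta|\le|x-y|^\theta$, and Jensen's inequality. ∎

*Proof of Theorem 1.6, first part.* By (4.3), for positive nondecreasing $f$ and $g$,
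$$\log\frac{\Phi_t(f)}{\Phi_t(g)}\le\theta\max_{\varepsilon t/2\le i<t}\log\frac{f(i)}{g(i)}. \tag{4.7}$$
We also use the following fact about real sequences:
$$y_t\le\theta\max_{\varepsilon t/2\le i<t}y_i+o(1)\quad\Longrightarrow\quad\limsup_t y_t\le0. \tag{4.8}$$
Indeed, such a sequence is bounded above by induction, and then $\limsup y_t\le\theta\limsup y_t$.

By Propositions 3.3 and 4.2 and the Borel–Cantelli lemma, $V(t)\sim\Phi_t(V)$ almost surely. Taking means in Proposition 4.2 and using Jensen's inequality,
$$v(t)\sim\widehat{\mathbb E}[\Phi_t(V)]\le\Phi_t(v).$$
So (4.7) and (4.8) apply to $y_t=\log(v(t)/V(t))$, and $\liminf V(t)/v(t)\ge1$ almost surely. As $V(t)/v(t)$ has mean one, bounded convergence gives
$$\widehat{\mathbb E}\,|V(t)/v(t)-1|=2\,\widehat{\mathbb E}\big[(1-V(t)/v(t))^+\big]\to0 .$$
This implies $L^1$ convergence under $\mathbb P$ too.

Applying (4.3) to each argument in turn, we obtain
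$$\widehat{\mathbb E}\,\widetilde{\mathbb E}\,|Z_t(V,\widetilde V)-Z_t(v,\widetilde V)|+\widetilde{\mathbb E}\,|Z_t(v,\widetilde V)-Z_t(v,v)|=o(Z_t(v,v)).$$
Hence $v(t)\sim\kappa\beta^\theta Z_t(v,v)^\theta\sim\Phi_t(v)$. Now (4.7) and (4.8) also apply to $y_t=\log(V(t)/v(t))$, which completes the almost sure convergence.

Since $u\sim L$, we have $Z_t(v,v)=\mathrm e^{L(t)/\theta+o(t^\eta)}$. Thus both quantities in (4.5) are $o(Z_t(v,v))$, and (1.4) follows. ∎

The same estimates show that, for two independent copies $V_1^R,V_2^R$ of $V^R$, under $\widehat{\mathbb P}$ and hence also under $\mathbb P$,
$$Z_t(V_1^R,V_2^R)/z(t)\to1\quad\text{in probability}. \tag{4.9}$$

## 5. Fine structure of the growth

This section is deterministic. Extend $v$ to $\mathbb R$ by $v(t):=v(\lfloor t\rfloor)$, with $v(t)=0$ for $t<1$. For nondecreasing functions write $(f*g)(t):=\int f(t-y)\,\mathrm dg(y)$, so that $z=v*v$. By (1.4),
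$$v(t)\asymp z(t)^\theta\qquad(t\ge2). \tag{5.1}$$

**Lemma 5.1.** *For $t\ge1$, $\ L(t)-C\log(t+2)\le u(t)\le L(t)+C$.*

*Proof.* Since $z(i+j)\ge v(i)v(j)$, (5.1) gives a constant $C_0$ with
$$u(i+j)\ge\theta\big(u(i)+u(j)\big)-C_0\qquad(i,j\ge1). \tag{5.2}$$
So $(2\theta)^{-k}\big(u(2^kt)-C_0/(2\theta-1)\big)$ is nondecreasing in $k$. Its limit is $L(t)$, which proves the upper bound.

For the lower bound it suffices to consider large integers $t$. Split $t=i+j$ by Lemma 3.2. By (5.2) and (3.2),
$$\bar u(t)-u(t)\le\theta\big(\bar u(i)-u(i)\big)+C\log(t+2).$$
As $\theta<1$, induction gives $\bar u(t)-u(t)\le C\log(t+2)$. Now use (3.3). ∎

**Lemma 5.2 (No corners).** *$L$ is continuously differentiable on $(0,\infty)$.*

*Proof.* Since $L$ is concave, differentiability suffices. Suppose that $L'_\mp(t_*)=\lambda\pm c_*$ for some $t_*>0$ and $c_*>0$. Put $\lambda_+:=\lambda-c_*$, which is positive by (3.4). We zoom in on the corners $T_k:=2^kt_*$ by setting
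$$w_k(y):=\mathrm e^{-L(T_k)}\,v(T_k+\theta^{-k}y),\qquad y\in\mathbb R.$$
By scaling,
$$L(T_k+\theta^{-k}y)-L(T_k)=(2\theta)^k\big[L(t_*+(2\theta)^{-k}y)-L(t_*)\big]. \tag{5.3}$$
Lemma 5.1, concavity and (5.1) therefore give, for large $k$,
$$w_k(y)\le C\mathrm e^{\lambda y-c_*|y|},\qquad w_k(0)\ge\mathrm e^{-Ck},\qquad w_{k+1}(\theta y)\asymp(w_k*w_k)(y)^\theta . \tag{5.4}$$
The last relation holds whenever $T_{k+1}+\theta^{-k}y\ge2$. As $2\theta>1$, this includes all $y\ge-Ck$ for large $k$.

*Step 1: a lower bound near the corner.* Let $P_k:=\sup_y\mathrm e^{-\lambda y}w_k(y)\ge\mathrm e^{-Ck}$. By (5.4), only $|y|\le Ck$ matters in this supremum. Fix $\alpha\in(0,1)$ with $\theta(1+\alpha)>1$. Interpolating between two bounds, $\mathrm e^{-\lambda y}w_k(y)\le CP_k^\alpha\mathrm e^{-(1-\alpha)c_*|y|}$. Hence
$$(w_k*w_k)(y)\le\sum_{l\in\mathbb Z}w_k(l+1)\,w_k(y-l)\le CP_k^{1+\alpha}\mathrm e^{\lambda y},$$
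and so $P_{k+1}\le CP_k^{\theta(1+\alpha)}$.

If $P_k$ fell below a certain positive constant for some large $k$, it would then decay doubly exponentially. This contradicts $P_k\ge\mathrm e^{-Ck}$. So $P_k\ge c$, and by (5.4) only bounded $y$ matter in the supremum. Since $w_k$ is nondecreasing, there is a $y_0>0$ with $w_k(y_0)\ge c$ for all large $k$.

*Step 2: a lower bound to the right of the corner.* Let $A:=\theta y_0/(1-\theta)$, so that $\theta(A+y_0)=A$. For $y\ge0$, (5.4) gives
$$w_{k+1}(A+\theta y)\ge c\big(w_k(A+y)\,w_k(y_0)\big)^\theta\ge c\,w_k(A+y)^\theta .$$
Iterate this $l=\lfloor\sqrt k\rfloor$ times. Since $\sum_j\theta^j<\infty$, we get
$$w_k(A+y)\ge c\,w_{k-l}(\theta^{-l}y)^{\theta^l},$$
with $c$ independent of $k$ and $y$. For fixed $y$, Lemma 5.1 and (5.3) give
$$\theta^l\log w_{k-l}(\theta^{-l}y)\ge\lambda_+y-o(1)-Ck\theta^l=\lambda_+y-o(1).$$
Thus there are constants $c_3,C_3$ such that
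$$\liminf_k w_k(y)\ge c_3\mathrm e^{\lambda_+y}\quad(y\ge A),\qquad w_k(y)\le C_3\mathrm e^{\lambda_+y}\quad(y\in\mathbb R).$$

*Step 3: the contradiction.* Fix $K\ge A$ with $C_3\mathrm e^{-\lambda_+K}\le c_3/2$. For every integer $N\ge2$,
$$\begin{aligned}\liminf_k\,(w_k*w_k)(NK)&\ge\liminf_k\sum_{l=1}^{N-1}\big[w_k(lK)-w_k((l-1)K)\big]\,w_k((N-l)K)\\&\ge\tfrac12c_3^2(N-1)\,\mathrm e^{\lambda_+NK}.\end{aligned}$$
But (5.4) bounds the left-hand side by $C\mathrm e^{\lambda_+NK}$, with $C$ independent of $N$. This fails for large $N$. ∎

Lemmas 3.1, 5.1 and 5.2 complete the proof of Theorem 1.6. On short windows we can remove the logarithmic error.

**Proposition 5.3 (Local linearity).** *If $t\to\infty$ and $h=O(t^{1-\eta})$ are integers, then*
$$u(t+h)-u(t)=hL'(t)+o(1).$$

*Proof.* We have $L'(2t)=\theta L'(t)$, and $L'$ is continuous. So $L'(t+h)\sim L'(t)$, and we may assume $h\ge0$. Write $I(t):=u(t+h)-u(t)$.

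*Step 1: one step back in time.* In this step we only assume $0\le h\le t^{1-3\eta/4}$. Call an integer $i$ *good for $t$* if
$$\varepsilon t\le i<t\qquad\text{and}\qquad L(i)+L(t-i)\ge L(t)/\theta-t^{\eta/2}.$$
Consider the sum $z(t+h)=\sum_{-h<i<t}\nabla v(t-i)\,v(i+h)$.

By Lemma 5.1 and (4.1), each term with $i<\varepsilon t$ is at most $\mathrm e^{L(t)/\theta-ct^\eta}$. For $i\ge\varepsilon t$, (3.4) gives $L(i+h)\le L(i)+Ct^{\eta/4}$. So for large $t$, every term that is not good is at most $\exp\{L(t)/\theta-t^{\eta/2}/2\}$. There are at most $2t$ terms, while $z(t)\ge t^{-C}\mathrm e^{L(t)/\theta}$. Hence the good terms make up a fraction $1-o(1)$ of the sum, uniformly in $h$, including $h=0$.

It follows that $z(t+h)/z(t)$ is $1+o(1)$ times a weighted average of $\mathrm e^{I(i)}$ over good $i$. By (1.4),
$$\theta\min_{i\text{ good}}I(i)-o(1)\le I(t)\le\theta\max_{i\text{ good}}I(i)+o(1). \tag{5.5}$$

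*Step 2: iteration.* Now let $h=O(t^{1-\eta})$, and iterate (5.5) $k:=\lfloor\sqrt{\log t}\rfloor$ times. This is allowed because all times encountered are at least $\varepsilon^kt=t^{1-o(1)}$. The errors are multiplied by powers of $\theta$, so they sum to $o(1)$.

It therefore suffices to show that $\theta^kI(t_k)=hL'(t)+o(1)$ for all sequences $t=t_0,t_1,\dots,t_k$ in which each $t_{l+1}$ is good for $t_l$. Put $x_l:=2^lt_l$. Since $\theta^k\log t\to0$, Lemma 5.1 and scaling give
$$\theta^kI(t_k)=\theta^k\big(L(t_k+h)-L(t_k)\big)+o(1)=hL'(\xi)+o(1)$$
for some $\xi\in[x_k,x_k+2^kh]$. As $hL'(t)$ is bounded, it remains to show that $L'(\xi)\sim L'(t)$.

*Step 3: the slope is preserved.* Let
$$G_t(x):=L(t)+L'(t)(x-t)-L(x)\ge0$$
be the gap between $L$ and its tangent at $t$. The points $x_{l+1}$ and $x':=2^{l+1}(t_l-t_{l+1})$ have midpoint $x_l$. By scaling,
$$G_t(x_{l+1})+G_t(x')=2G_t(x_l)+(2\theta)^{l+1}\big[L(t_l)/\theta-L(t_{l+1})-L(t_l-t_{l+1})\big].$$
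The bracket is at most $t^{\eta/2}$, and $G_t(x_0)=0$. Hence $G_t(x_k)\le k2^kt^{\eta/2}=o(t^\eta)$. Also, $\xi-x_k=o(t)$.

Divide $t$, $x_k$ and $\xi$ by a power of two that brings $t$ into $[1,2]$. This leaves $L'(\xi)/L'(t)$ unchanged, and after rescaling $G_t(x_k)\to0$ and $\xi-x_k\to0$. Let $(t^\circ,x^\circ)\in[1,2]\times[0,\infty]$ be a subsequential limit of $(t,x_k)$.

We have $x^\circ<\infty$, because $L$ is sublinear and $L'(t^\circ)>0$. So $G_{t^\circ}(x^\circ)=0$. We also have $x^\circ>0$, because otherwise $L$ would be linear on $[0,t^\circ]$, which the scaling relation excludes. Thus $x^\circ$ is an interior minimum of $G_{t^\circ}$, and $L'(x^\circ)=L'(t^\circ)$. Continuity of $L'$ finishes the proof. ∎

## 6. Typical distances and coexistence

*Proof of Theorem 1.5 and Remark 1.7.* By Proposition 5.3, $v(t+1)\sim v(t)$, so $v(a(r))\sim\kappa r^d$. Lemma 5.1 then gives $L(a(r))=d\log r+O(\log\log r)$. Together with (3.4), this yields the claims about $a(r)$.

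Let $b_0(r):=\theta/L'(a(r))\asymp(\log r)^{\Delta-1}$. By Proposition 5.3, for each $y\in\mathbb R$,
$$v\big(\lceil a(r)+yb_0(r)\rceil\big)\sim\kappa r^d\mathrm e^{\theta y}.$$
Since $(\mathrm e^{1/s}r)^d=r^d\mathrm e^\theta$, taking $y$ slightly below and slightly above $1$ shows that $b(r)\sim b_0(r)$. By Proposition 5.3 and (1.4),
$$\beta\,z\big(\lceil a(r)+yb(r)\rceil\big)\sim r^s\mathrm e^{y}. \tag{6.1}$$

We now prove (1.3). Fix real numbers $y_{ij}$, and set $t_{ij}:=\lceil a(n)+y_{ij}b(n)\rceil$. Then $d\log n=L(t_{ij})+o(t_{ij}^\eta)$, so Lemma 4.1 applies both on $\mathbb Z^d$ and on $\mathbb T_n$. Let $R_{ij}$ be the radius attached to $t_{ij}$ in Section 4. By (4.2), $R_*:=\max_{i<j}R_{ij}=o(n)$.

By (4.4) and $W\ge w_0$, the events $\{D(x_i,x_j)<t_{ij}\}$ and $M_{t_{ij}}(x_i,x_j)$ differ by an event of probability $o(1)$.

Condition on the weights and on all edges of length at most $2R_*$. The Euclidean balls of radius $R_*$ around the $x_i$ are at mutual distances of order $n$. So the events $M_{t_{ij}}(x_i,x_j)$ depend on disjoint sets of unrevealed edges, and are conditionally independent. By (2.4), (4.9) and (6.1), the conditional probability that $M_{t_{ij}}(x_i,x_j)$ fails tends in probability to $\exp\{-\mathrm e^{y_{ij}}\delta_{ij}^{-s}\}$. Bounded convergence gives
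$$\mathbb P\big(D(x_i,x_j)\ge t_{ij}\text{ for all }i<j\big)\to\prod_{i<j}\exp\{-\mathrm e^{y_{ij}}\delta_{ij}^{-s}\},$$
which is (1.3). On $\mathbb Z^d$ the parameter $n$ need not be an integer, and the choice $k=2$, $n=|x|$ gives (1.2). ∎

*Proof of Theorem 1.2.* By induction on time, a vertex $x$ is painted at time $\min_j(h_j(n)+D(x_j,x))$, by a color that attains this minimum.

Let $\zeta,\zeta'$ be distinct points of $(\mathbb R/\mathbb Z)^d\setminus\{\xi_1,\dots,\xi_k\}$. Put $x:=\lfloor n\zeta\rfloor$ and $x':=\lfloor n\zeta'\rfloor$, coordinatewise, and apply (1.3) to $x_1,\dots,x_k,x,x'$. This gives
$$\Big(\frac{h_j(n)+D(x_j,x)-a(n)}{b(n)}\Big)_{j\le k}\xrightarrow{\ d\ }\big(\log(E_j/\lambda_j)\big)_{j\le k},\qquad\lambda_j:=\mathrm e^{-h_j}|\zeta-\xi_j|^{-s},$$
where the $E_j$ are independent exponential variables with mean one. The corresponding vector for $x'$ converges jointly with it, to an independent limit.

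The minimum of the $E_j/\lambda_j$ is almost surely attained at a single index, so the rule for simultaneous arrivals plays no role. That index is $i$ with probability $\lambda_i/\sum_j\lambda_j=f_i(\zeta)$. Hence
$$\mathbb P(x\in\mathcal C_i)\to f_i(\zeta),\qquad\mathbb P(x,x'\in\mathcal C_i)\to f_i(\zeta)f_i(\zeta').$$
Integrate over $\zeta$ and $\zeta'$. By dominated convergence, the mean of $n^{-d}\sum_{x\in\mathcal C_i}\varphi(x/n)$ tends to $\int\varphi f_i$, and its variance tends to zero. ∎

*Proof of Corollary 1.3.* Take $x_i=\lfloor n\xi_i\rfloor$ with $\xi_1,\xi_2$ independent and uniform. Apply Theorem 1.2 conditionally on them, with $\varphi\equiv1$ and $h_1=h_2=0$. The reflection $\zeta\mapsto\xi_1+\xi_2-\zeta$ preserves volume and exchanges $f_1$ and $f_2$. Since $f_1+f_2=1$, both have integral $1/2$. ∎
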